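\documentclass[twoside,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\let\theta\vartheta
\let\phi\varphi
\let\eps\varepsilon
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathcal N}
\newcommand{\Y}{\mathcal Y}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cD}{\mathcal D}
\newcommand{\cI}{\mathcal I}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\dt}{\partial_t}
\newcommand{\iO}{\int_\Omega}
\newcommand{\goes}{\rightsquigarrow}

\begin{document}

\title{Small-time global exact controllability\\ of the Cahn--Hilliard equation\\
and of the conserved phase field system}
\author{Claude}
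\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the Cahn--Hilliard equation and the conserved phase field system in a bounded
domain of dimension two or three, with the classical double-well potential. The control is a
bounded mass source in the first case and a bounded heat source in the second, and it is
supported in an arbitrarily small open set. We prove that every initial state can be driven
exactly onto every trajectory with the same mass, in an arbitrarily short time and without any
smallness assumption. The proof uses the cubic term itself to carry the action of the control
across the domain. For logarithmic and obstacle potentials we prove that the Cahn--Hilliard
equation is approximately controllable.
\end{abstract}

\section{Introduction}

This paper is about steering phase separation from a small part of the body in which it
occurs. The models, posed in $Q:=(0,T)\times\Omega$, are the conserved phase field
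system~\cite{Cag}
\begin{equation}\label{PF}
\dt\theta+\ell\dt\phi-\Delta\theta=u,\qquad \dt\phi-\Delta\mu=0,\qquad
\mu=-\Delta\phi+\cW'(\phi)-\gamma\theta
\end{equation}
and its isothermal counterpart, the Cahn--Hilliard equation~\cite{CH}
\begin{equation}\label{CHe}
\dt\phi-\Delta\mu=h,\qquad \mu=-\Delta\phi+\cW'(\phi).
\end{equation}
The unknowns are the temperature $\theta$, the order parameter $\phi$ and the chemical
potential~$\mu$, all subject to homogeneous Neumann conditions. The constants $\ell,\gamma$ are
positive. The control is the heat source $u$ or the mass source $h$, and it is confined to an
open set $\omega\subset\Omega$. Our main concern is the potential
\[
\cW_{reg}(r)=\tfrac14(r^2-1)^2 .
\]

Colli, Gilardi, Marinoschi and Rocca \cite{CGMR} look for a bounded heat source that brings the
solution of \eqref{PF} as close as possible to prescribed targets. They prove that an optimal
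control exists and derive first order necessary conditions. This leaves a prior question
unanswered: which targets can be approached or reached at all, when the source acts only on a
part of the body?

The answers we know are local, or need a different nonlinearity or a control acting everywhere.
System \eqref{PF} is locally stabilizable with two localized controls \cite{BCGM}; local
controllability of the nonconserved system is studied in \cite{ABDK,Barbu}. For equations of
Cahn--Hilliard type, D\'\i az and Ramos \cite{DR} proved approximate controllability when the
nonlinearity grows at most linearly, which excludes $\cW_{reg}$. Local exact controllability is
treated in \cite{Guz} and, for a coupling with the Burgers equation, in \cite{BDMM}. See also
\cite{GK} for linear fourth order equations and \cite{DG} for targets prescribed at finitely many
points. The closest global result is \cite{HMT}. There the equation on the torus is first driven
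near zero by finitely many Fourier modes, supported on the whole torus, and only then by a
localized control.

There is a reason to expect a negative answer for large data. For the Allen--Cahn equation, the
cubic term bounds the solution away from $\omega$ independently of the control, so that even
approximate controllability fails (cf.~\cite{FZ,FI}).

We prove that for conserved dynamics the answer is positive, and that the mass is the only
obstruction. For all $\omega$ and $T$, both \eqref{PF} and \eqref{CHe} are globally exactly
controllable to trajectories by one bounded control. To our knowledge this is the first global
result for these models with the quartic potential and a localized control.

The mechanism is the following. From a small ball we create a chemical potential, or a
temperature, close to a large multiple of a harmonic function with $2k$ sectors of alternating
sign. For large $k$ this field is huge in a solid torus $D$ (an annulus in the plane) that extends
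far beyond the ball, and it is negligible outside $D$. The cubic term then turns $D$ into an almost
perfect conductor, and the mass that was in $D$ is swept onto $\partial D$. When the field is
switched off, neighbouring sectors annihilate each other. The net effect is a linear operation,
namely Poincar\'e's balayage. By sweeping out of a shrinking family of tori we can write any
profile in $D$. Then $D$ can serve as a new control region, and we repeat the argument.

Using a large excursion that starts and ends at rest is the idea of Coron's return method
\cite{Coron}, which was applied to slow diffusion in one dimension in \cite{CDDM}. The successive
enlargement of the set of controls follows the saturation technique of \cite{JK,AS}, with open
sets in place of Fourier modes. The last, local step combines analyticity in time with an elliptic
Carleman estimate, in the spirit of \cite{LO,LR95}, and ends with a superlinear iteration of the
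kind used in \cite{ACU}.

For singular potentials we obtain less, namely approximate controllability of \eqref{CHe}. We do
not treat \eqref{PF} with such potentials, the viscous variant in \cite{CGMR}, or dimension one.

The results are stated in Section~\ref{STAT}. Section~\ref{STATE} contains the basic estimate and
the saturation framework, and Section~\ref{OSC} constructs the excursion. Approximate and exact
controllability are proved in Sections~\ref{APPROX} and~\ref{EXACT}. Singular potentials are the
subject of Section~\ref{SING}.

\section{Statement of the problem and results}\label{STAT}

Let $\Omega\subset\R^n$, $n\in\{2,3\}$, be a smooth bounded connected open set. Let
$\omega\subset\Omega$ be open and nonempty, and let $T>0$. We put
\[
H:=L^2(\Omega),\qquad V:=H^1(\Omega),\qquad W:=\{v\in H^2(\Omega):\ \partial_nv=0\}.
\]
The mean of $v\in V'$ is $v_\Omega:=|\Omega|^{-1}\langle v,1\rangle$, and $V_0$, $V_0'$ are the
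subspaces of $V$, $V'$ with zero mean. We write $A$ for the operator $-\Delta$ with Neumann
conditions, acting from $V$ to $V'$ or from $H$ to $W'$, and $\N:V_0'\to V_0$ for its inverse. The
scalar product of $V'$ is
\[
(v,w)_*:=\langle v-v_\Omega,\N(w-w_\Omega)\rangle+v_\Omega w_\Omega .
\]

A control $u$ or $h$ is \emph{admissible} if it belongs to $L^\infty(Q)$ and vanishes outside
$(0,T)\times\omega$. For $h$ we also require $h(t)_\Omega=0$, so that $\phi_\Omega$ is constant in
both models. For $\cW=\cW_{reg}$, initial data $\theta_0\in H$, $\phi_0\in V$ and an admissible
control, each model has a unique solution (see \cite{CGMR} and Section~\ref{STATE}). We call it
\emph{free} if the control vanishes. Here is the main result.

\begin{theorem}\label{Exact}
Let $\cW=\cW_{reg}$, $\theta_0\in H$ and $\phi_0\in V$.

$i)$ For every free solution $\hat\phi$ of \eqref{CHe} with $\hat\phi_\Omega=(\phi_0)_\Omega$ there
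is an admissible $h$ such that the solution of \eqref{CHe} starting from $\phi_0$ satisfies
$\phi(T)=\hat\phi(T)$.

$ii)$ For every free solution $(\hat\theta,\hat\phi)$ of \eqref{PF} with
$\hat\phi_\Omega=(\phi_0)_\Omega$ there is an admissible $u$ such that the solution of \eqref{PF}
starting from $(\theta_0,\phi_0)$ satisfies $\theta(T)=\hat\theta(T)$ and $\phi(T)=\hat\phi(T)$.
\end{theorem}

In particular, every equilibrium with the right mass can be reached exactly, whether it is stable
or not. This includes the homogeneous mixture.

\begin{corollary}\label{Approx}
Under the same assumptions, the states of \eqref{PF} reachable at time $T$ are dense in
$\{(\theta,\phi)\in H\times V:\ \phi_\Omega=(\phi_0)_\Omega\}$. The analogous statement holds
for~\eqref{CHe}.
\end{corollary}

These two results immediately determine what can be achieved in the terminal cost problem
of~\cite{CGMR}.

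\begin{corollary}
Let $\theta_1,\phi_1\in H$ and $\kappa_3,\kappa_4\ge0$. Let $j(M)$ be the infimum of
\[
\frac{\kappa_3}2\iO(\theta(T)-\theta_1)^2+\frac{\kappa_4}2\iO(\phi(T)-\phi_1)^2
\]
over the solutions of \eqref{PF} with $\cW=\cW_{reg}$, initial datum $(\theta_0,\phi_0)$ and
$|u|\le M1_\omega$. Then
\[
\lim_{M\to\infty}j(M)=\frac{\kappa_4}2\,|\Omega|\,\bigl((\phi_1-\phi_0)_\Omega\bigr)^2 .
\]
If $(\theta_1,\phi_1)$ is an equilibrium with the mass of $\phi_0$, then $j(M)=0$ for all large $M$.
\end{corollary}

For the last result we assume instead that
\begin{equation}\label{hpsing}
\cW\in C^0([-1,1]),\qquad \cW=+\infty\ \text{outside }[-1,1],\qquad
\cW(r)+c_0r^2\ \text{is convex for some }c_0 .
\end{equation}
This covers the logarithmic and the double obstacle potential. For $m_0\in(-1,1)$ we set
$\mathcal K:=\{v\in H:\ |v|\le1,\ v_\Omega=m_0\}$.

\begin{theorem}\label{Singular}
Assume \eqref{hpsing}. For all $\phi_0,\phi_1\in\mathcal K$ and $\eps>0$ there is an admissible $h$
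such that the solution of \eqref{CHe} starting from $\phi_0$ satisfies
$\|\phi(T)-\phi_1\|_*\le\eps$.
\end{theorem}

In the proofs, $c$ denotes positive constants whose value may change at each occurrence. They
never depend on the controls.

\section{The state system and instantaneous transitions}\label{STATE}

Up to the end of Section~\ref{EXACT} we take $\cW=\cW_{reg}$ and fix the mean $m_0$ of $\phi$. We
may assume that $\omega$ is a ball. The two models are treated together. Formulas are written for
\eqref{PF} in terms of
\[
y=(e,\phi),\qquad e:=\theta+\ell\phi .
\]
For \eqref{CHe} one deletes the first component of each pair, the heat equation, and all terms
containing $\gamma$ or $\ell$. We set
\[
\Y_0:=V'\times V_0',\qquad \|(e,\phi)\|^2:=\frac\gamma\ell\|e\|_*^2+\|\phi\|_*^2,\qquad
\cV:=H\times V_0,\qquad \Y:=(0,m_0)+\Y_0 .
\]
An \emph{input} is a pair $(u,f)\in L^2(0,T;V'\times V')$. A corresponding \emph{solution} is a
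function $y\in C^0([0,T];\Y)$ with $e\in L^2(Q)$ and $\phi\in L^2(0,T;V)\cap L^4(Q)$ such that
\begin{gather}
\dt e+A\theta=u\quad\text{in }W',\qquad\text{where }\theta=e-\ell\phi,\label{eqe}\\
\frac d{dt}(\phi,\zeta)_*+\iO\nabla\phi\cdot\nabla\zeta+\iO(\phi^3-\phi-\gamma\theta)\zeta
=\langle f,\zeta\rangle\qquad\forall\zeta\in V_0 .\label{eqphi}
\end{gather}
An admissible $u$ gives the input $(u,0)$, and an admissible $h$ gives $(0,\N h)$. The computation
below shows that the underlying operator is monotone and coercive up to a multiple of the identity
of $\Y_0$. Hence there is a unique solution for every input and every initial datum in $\Y$
\cite[Ch.~2, Sect.~1]{Lions}.

\begin{lemma}\label{Stab}
Let $y_1,y_2$ be solutions on $[t_1,t_2]\subset[0,T]$ whose inputs satisfy
\[
\|u_1-u_2\|_*\le\eta(t),\qquad
|\langle f_1-f_2,\zeta\rangle|\le\eta(t)\bigl(\|\zeta\|_V+\|\phi_2\zeta\|_H\bigr)\quad\forall\zeta\in V_0 .
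\]
Then $y=(e,\phi):=y_1-y_2$ satisfies
\[
\sup_{[t_1,t_2]}\|y\|^2+\int_{t_1}^{t_2}\bigl(\|y\|_\cV^2+\|\phi\|_{L^4}^4+\|\phi_2\phi\|_H^2\bigr)
\le c\Bigl(\|y(t_1)\|^2+\int_{t_1}^{t_2}\eta^2\Bigr),
\]
where $c$ depends only on $\Omega,T,\ell,\gamma$.
\end{lemma}

\begin{proof}
Taking the scalar product in $\Y_0$ of the difference of the equations with $y$, we get
\begin{multline*}
\frac12\frac d{dt}\|y\|^2+\frac\gamma\ell\|\theta-\theta_\Omega\|_H^2+\|\nabla\phi\|_H^2
+\iO(\phi_1^3-\phi_2^3)\phi\\
=\|\phi\|_H^2+\frac\gamma\ell(u_1-u_2,e)_*+\langle f_1-f_2,\phi\rangle .
\end{multline*}
We have $(\phi_1^3-\phi_2^3)\phi\ge\max\{\frac14\phi^4,\frac34\phi_2^2\phi^2\}$ and
$\|\phi\|_H^2\le\|\nabla\phi\|_H\|\phi\|_*$. The inequalities of Young, Poincar\'e and Gronwall give
the result.
\end{proof}

Let $\cR_\delta(y)$ be the closure in $\Y$ of the set of states reachable from $y$ at times
$t\le\delta$ by admissible controls. We write
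\[
y\goes y'\qquad\text{if }y'\in\cR_\delta(y)\text{ for every }\delta>0 .
\]
By Lemma~\ref{Stab}, solutions are Lipschitz functions of the initial datum, uniformly in the
control. Hence $y'\in\cR_\delta(y)$ implies $\cR_{\delta'}(y')\subset\cR_{\delta+\delta'}(y)$, and the
relation $\goes$ is transitive and has closed graph. It follows that
\[
\cT:=\{b\in\Y_0:\ y\goes y+sb\ \text{ for all }y\in\Y,\ s\in\R\}
\]
is a closed linear subspace. Put $\cD:=\Y_0\cap C_c^\infty(\Omega)^2$ and
$\cI(b_1,b_2):=(b_1,\N b_2)$. Let $\cZ$ be the closure of $\cI(\cT\cap\cD)+(\{0\}\times\R)$ in
$V'\times V'$; note that adding a constant to $f$ does not affect \eqref{eqphi}. An input with
values in $\cZ$ is called \emph{virtual}.

\begin{lemma}\label{Virt}
$i)$ If $b\in\cD$, the solution with datum $y_0$ and input $\cI b/\delta$ satisfies
$y(\delta)\to y_0+b$ as $\delta\to0$.

$ii)$ Every solution with a virtual input satisfies $y(\delta)\in\cR_{2\delta}(y(0))$.
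\end{lemma}

\begin{proof}
Let $y$ be a solution, $b\in\cD$, and let $a(t)$ be an affine function with $|a|\le1$. Then $y+ab$
is a solution, and its input exceeds that of $y$ by $a'\cI b$ plus a remainder which is pointwise
bounded by $c|a|(1+\phi^2)$, with $c$ depending on $b$. Recall that $\phi^2\in L^2(Q)$.

For $i)$ we take the free solution as $y$ and $a=t/\delta$. The remainder tends to zero in
$L^2((0,\delta)\times\Omega)$, and Lemma~\ref{Stab} applies.

For $ii)$, by approximation with step functions, we may assume that the input is a constant
$\cI b$ with $b\in\cT\cap\cD$. Let $t_j=j\delta/N$ and $a=t_j-t$ on $[t_j,t_{j+1})$. Then $y+ab$
jumps by $b\delta/N$ at $t_1,\dots,t_N$, and between the jumps its input is $O(1/N)$ in $L^2$. We
compare it with the free evolution undergoing the same jumps. The difference is continuous in
time, so by the proof of Lemma~\ref{Stab} it tends to zero as $N\to\infty$. Since $b\in\cT$, each
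jump can be approximated in an arbitrarily short time.
\end{proof}

We call an open set $U\subset\Omega$ \emph{accessible} if $(0,\Delta\zeta)\in\cT$ for all
$\zeta\in C_c^\infty(U)$. By partitions of unity, any union of accessible sets is accessible.

\begin{lemma}\label{Access}
The ball $\omega$ is accessible. If $U\supset\omega$ is accessible and connected, then $\cZ$
contains $(0,f)$ for all $f\in L^2(U)$. Moreover, let $v\in L^2(U)$, or let $v\in V'$ have compact
support in $U$. Then $(v,0)\in\cZ$ in the case of \eqref{PF}, and $(0,\N v)\in\cZ$ in the case of
\eqref{CHe}, provided there that $v_\Omega=0$.
\end{lemma}

\begin{proof}
The claim on $f$ holds because $\N\Delta\zeta=\zeta_\Omega-\zeta$. By approximation it is enough to
consider $v\in C_c^\infty(U)$.

Consider \eqref{CHe}. By Lemma~\ref{Virt}\,$i)$, $\cT$ contains the functions in $C_c^\infty(\omega)$
with zero mean, so $\omega$ is accessible. An element of $L^2(U)$ orthogonal to these functions and
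to $\Delta C_c^\infty(U)$ is harmonic in $U$ and constant in $\omega$, hence constant. Thus $\cT$
contains all the elements of $L^2(U)$ with zero mean.

Consider \eqref{PF} and let $\zeta\in C_c^\infty(\omega)$. By Lemma~\ref{Virt}\,$i)$,
$(\zeta,0)\in\cT$. If $y$ has input $(0,\gamma\zeta/\delta)$, then $y+(\zeta/\delta,0)$ has the
admissible input $(-\Delta\zeta/\delta,0)$. Hence $y(\delta)\in\cR_{2\delta}(y(0))$. Letting
$\delta\to0$ and using Lemma~\ref{Virt}\,$i)$ again, we find $(0,\Delta\zeta)\in\cT$.

Next let $\zeta\in C_c^\infty(U)$ and let $y$ have input $(-\ell\Delta^2\zeta/\delta,0)$. Then
$y+(0,\Delta\zeta/\delta)$ has an input $(0,f)$ with $f\in L^2((0,\delta)\times U)$, which is
virtual. In the same way we obtain $(\Delta^2\zeta,0)\in\cT$. A biharmonic function in $U$ that
vanishes in $\omega$ is zero, so $\Delta^2C_c^\infty(U)+C_c^\infty(\omega)$ is dense in $L^2(U)$.
Therefore $(v,0)\in\cT$.
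\end{proof}

\section{An oscillating trajectory}\label{OSC}

Let $U\supset\omega$ be accessible and connected. We take Cartesian coordinates with origin at any
point of $U$, and radii $r_0<R$ with $\overline B_{r_0}\subset U$ and $\overline B_R\subset\Omega$.
We write $x_1+ix_2=\rho e^{i\alpha}$, $r=|x|$, $\hat r=\max\{r,r_0\}$, and set
\[
\Lambda(x):=\hat r^2/\rho\in[\hat r,+\infty],\qquad D_s:=\{\Lambda<s\}\subset B_s
\quad\text{for }r_0\le s<R .
\]
The set $D_{r_0}$ is empty. For $s>r_0$, $D_s$ is an annulus if $n=2$. If $n=3$, it is obtained by
rotating the convex set $\{\rho^2+x_3^2<s\rho,\ \rho>r_0^2/s\}$. In both cases it is a connected
Lipschitz domain that meets $U$, and its closure does not contain the origin.

\begin{proposition}\label{Carrier}
Let $s\in(r_0,R)$, $\delta>0$ and $j\ge2$. There is a solution $\bar y=(\bar e,\bar\phi)$ on
$[0,2\delta]$, with mean $0$ in place of $m_0$, that has the following properties.
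\begin{itemize}
\item[$a)$] $\|\bar y(0)\|+\|\bar y(2\delta)\|\le1/j$.
\item[$b)$] $|\bar\phi(t,x)|\le1$ whenever $\operatorname{dist}(x,D_s)\ge1/j$.
\item[$c)$] For $t\in[\delta/j,\delta]$, the set $\{x\in D_s:\ |\bar\phi(t,x)|<j\}$ has measure at
most $1/j$.
\item[$d)$] Its input is the sum of a virtual input and a pair $(\bar u,\bar f)$ such that
\[
\|\bar u(t)\|_*\le1,\qquad
|\langle\bar f(t),\zeta\rangle|\le\|\zeta\|_V+(1+|\Omega|^{1/2})\|\bar\phi(t)\zeta\|_H
\quad\forall\zeta\in V_0 .
\]
\end{itemize}
\end{proposition}

The essential point is that the bounds in $d)$ depend neither on $\delta$ nor on $j$.

\begin{proof}
Fix a smooth function $\sigma:[0,2\delta]\to[r_0/2,s]$ that equals $s$ on $[\delta/j,\delta]$ and
$r_0/2$ near both endpoints. Let $L:=\max|\sigma'/\sigma|$. The construction depends on an integer
$k$, which tends to infinity. In this proof $c$ may depend on $\sigma$, but not on $k$ or $t$.

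\medskip\noindent\textbf{Step 1. The driving field.} Let
\[
G:=\rho^k\,\hat r^{\,2-n-2k}\sin k\alpha,\qquad S:=B_R\cap\{\rho>0,\ 0<\alpha<\pi/k\}.
\]
The function $G$ is a harmonic polynomial for $r<r_0$ and the Kelvin transform of that polynomial
for $r>r_0$. In $S$ it is the smaller of the two, so it is positive and superharmonic. By
homogeneity, $|\nabla G|\ge kG/R$ a.e.\ in $S$. Put
\[
M:=|\sigma^kG|^{1/3}=E\,|\sin k\alpha|^{1/3},\qquad E:=(\sigma/\Lambda)^{k/3}\,\hat r^{\,(2-n)/3}.
\]
For large $k$ we then have, in the sense of distributions in $S$,
\begin{equation}\label{barrier}
-\Delta M\ge\frac29\frac{|\nabla G|^2}{G^2}M\ge\frac{2k^2}{9R^2}M,\qquad
(\dt-\Delta)M\ge\frac{k^2}{9R^2}M .
\end{equation}

We define $F:=g(t,r)\,G$. For \eqref{CHe} we take $g=\sigma^k$, so that $\Delta F=0$ for $r>r_0$.
For \eqref{PF} we take $g=\sigma^k$ if $r\le r_0$, if $r=R$ and if $t=0$, and we require
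\[
\mathcal Lg:=\dt g-\partial_r^2g+\frac{2k+n-3}r\,\partial_rg=0\qquad\text{for }r_0<r<R .
\]
This means that $(\dt-\Delta)F=0$ for $r_0<r<R$. Since
\[
\mathcal L(\sigma^kr^a)=\bigl(k\sigma'/\sigma+a(2k+n-2-a)r^{-2}\bigr)\sigma^kr^a,
\]
the functions $\sigma^k(r/r_0)^{\pm LR^2}$ are upper and lower barriers for $g$ when $k$ is large.
The maximum principle also gives $Lkg\pm\dt g\ge0$. Thus, in both cases,
\begin{equation}\label{Fest}
c^{-1}M^3\le F\le cM^3,\qquad|\dt F|\le LkF\qquad\text{in }S .
\end{equation}

\medskip\noindent\textbf{Step 2. Upper bounds.} We solve
\[
-\Delta\Phi+\Phi^3=F,\qquad-\Delta\Xi=\dt\Phi,\qquad(\dt-\Delta)\Theta=-\ell\dt\Phi,\quad\Theta(0)=0
\]
in $B_R$, with zero values on $\partial B_R$. By the implicit function theorem, $\Phi$ is $C^1$ in
time with values in $W^{2,p}(B_R)$ for every finite $p$. The function $F$ is odd with respect to
each of the hyperplanes forming $\{\sin k\alpha=0\}$. By uniqueness, so are $\Phi,\Xi,\Theta$. Hence
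they vanish on $\partial S$, and it suffices to estimate them in $S$.

There $\Phi\ge0$. By \eqref{barrier} and \eqref{Fest}, $cM$ is a supersolution of the equation for
$\Phi$. Moreover,
\[
(-\Delta+3\Phi^2)(Lk\Phi\pm\dt\Phi)=Lk(F+2\Phi^3)\pm\dt F\ge0,
\]
so that $|\dt\Phi|\le Lk\Phi\le ckM$. By \eqref{barrier}, $cM/k$ is then a barrier for $\Xi$ and
for $\Theta$. We conclude that
\begin{equation}\label{upper}
|\Phi|\le cM,\qquad|\Xi|+|\Theta|\le cM/k\qquad\text{in }B_R .
\end{equation}

Let $\chi\in C_c^\infty(B_R)$ be radial and equal to $1$ near $\overline B_s$. We define
\[
\bar\phi:=\chi\Phi,\qquad\bar\theta:=\chi(F/\gamma+\Theta),\qquad\bar e:=\bar\theta+\ell\bar\phi .
\]
By oddness, $\bar\phi$ has zero mean. As $k\to\infty$, $M$ tends to zero uniformly at $t=0$, at
$t=2\delta$, and at any fixed positive distance from $D_s$. This gives $a)$ and $b)$.

\medskip\noindent\textbf{Step 3. A lower bound.} On $\{E\ge1\}$ we have $\Lambda\le s(1+c/k)$. Hence
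$\chi=1$ and $\rho\ge r_0^2/(2s)$ on this set when $k$ is large. Let $d:=\rho|\sin k\alpha|/k$. We
claim that
\begin{equation}\label{lower}
M\le c|\bar\phi|\qquad\text{on }\{E\ge1,\ Md\ge1\}.
\end{equation}
Let $x\in S$ belong to this set. Since $d$ is $1$-Lipschitz, the ball $B$ of centre $x$ and radius
$d(x)/2$ lies in $S$, and $d\ge d(x)/2$ in $B$. As $|\nabla\log G|\le4/d$, we get $F\ge M(x)^3/c$
in~$B$. The function
\[
v(x'):=\kappa M(x)\bigl(1-4|x'-x|^2/d(x)^2\bigr)
\]
vanishes on $\partial B$ and satisfies $-\Delta v+v^3\le(8n\kappa+\kappa^3)M(x)^3$ in $B$. For a
small $\kappa>0$ independent of $k$, comparison gives $\Phi(x)\ge\kappa M(x)$. This
proves~\eqref{lower}.

Next, let $N_k(t)$ be the part of $\{E\ge1\}$ where $E\le k^2$ or $|\sin k\alpha|\le k^{-1/2}$. On
$\{1\le E\le k^2\}$ we have $|\log(\sigma/\Lambda)|\le ck^{-1}\log k$, and the level sets of
$\Lambda$ have measure zero. Therefore $|N_k(t)|\to0$ uniformly in $t$. On the rest of $\{E\ge1\}$
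we have $M\ge k^{11/6}$ and $d\ge k^{-3/2}/c$. For large $k$, \eqref{lower} thus yields
\begin{equation}\label{large}
|\bar\phi|\ge k\qquad\text{on }\{E\ge1\}\setminus N_k(t).
\end{equation}
This implies $c)$, because $E\to\infty$ in $D_s$ when $\sigma=s$.

\medskip\noindent\textbf{Step 4. The input.} In this step $o(1)$ denotes terms that tend to zero in
$V'$, uniformly in $t$. All the terms produced by the cutoff are of this kind. Indeed,
$\Delta(\chi v)-\chi\Delta v=2\operatorname{div}(v\nabla\chi)-v\Delta\chi$, and $M\to0$ uniformly
on $\{\chi\ne1\}$. In particular $\N\dt\bar\phi=\chi\Xi+o(1)$. For \eqref{PF}, the input of $\bar y$
is therefore
\[
\bigl(\gamma^{-1}\chi(\dt-\Delta)F,\,0\bigr)+\bigl(o(1),\ \chi(\Xi-\gamma\Theta)-\bar\phi+o(1)\bigr).
\]
For \eqref{CHe} it is $\N(-\chi\Delta F)+\bigl(\chi\Xi-\bar\phi+o(1)\bigr)$. In each case the source in
the first summand is odd and supported in $\overline B_{r_0}$, so that summand is virtual by
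Lemma~\ref{Access}. Clearly $|\iO\bar\phi\zeta|\le|\Omega|^{1/2}\|\bar\phi\zeta\|_H$. In view of
\eqref{upper}, property $d)$ will follow for large $k$ from
\begin{equation}\label{key}
\frac1k\int_{B_R}M|\zeta|\le\eps_k\bigl(\|\zeta\|_V+\|\bar\phi\zeta\|_H\bigr)\quad\forall\zeta\in V,
\qquad\text{with }\eps_k\to0 .
\end{equation}

The contributions of $\{E<1\}$ and of the set in \eqref{lower} obey this bound with $\eps_k=c/k$.
There remains $\{E\ge1,\ Md<1\}$. The set $\{E\ge1\}$ is a union of circles along which only
$\alpha$ varies. Split each circle into $4k$ arcs $J$, each joining a zero of $\sin k\alpha$ to an
adjacent extremum. On $J$, both $M$ and $d$ increase with the arc length $l$ measured from the zero,
and $d\ge2l/\pi$. Hence $\int_{J\cap\{Md<1\}}M\,dl\le\pi/2$. Since $|J|=\pi\rho/(2k)$, we obtain
\[
\frac1k\int_{J\cap\{Md<1\}}M|\zeta|\,dl\le\frac\pi{2k}\sup_J|\zeta|
\le\int_J\Bigl(\frac{|\zeta|}\rho+\frac\pi{2k}|\nabla\zeta|\Bigr)dl .
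\]
We sum over the arcs and integrate over the circles. The result is at most
$c\int_{\{E\ge1\}}|\zeta|+ck^{-1}\|\zeta\|_V$. Finally, \eqref{large} gives
\[
\int_{\{E\ge1\}}|\zeta|\le|N_k(t)|^{1/2}\|\zeta\|_H+ck^{-1}\|\bar\phi\zeta\|_H ,
\]
and \eqref{key} is proved.
\end{proof}

\section{Approximate controllability}\label{APPROX}

We keep the setting of Section~\ref{OSC}. Let $X_s$ be the closed subspace of those elements of
$V_0'$ that vanish in $D_s$ as distributions, and let $P_s$ be the orthogonal projection onto it.
Since $(v,\Delta\zeta)_*=-\langle v,\zeta\rangle$ for $v\in V_0'$ and $\zeta\in C_c^\infty(\Omega)$,
we have
\begin{equation}\label{perp}
X_s^\perp=\Delta H_0^1(D_s),
\end{equation}
where functions are extended by zero. Thus $P_s$ is the balayage out of $D_s$.

Let $\cD_s$ be the set of functions in $C^\infty(\overline\Omega)$ that have zero mean and vanish
near $\overline D_s$. As $D_s$ is Lipschitz, $\cD_s$ is dense in $V\cap X_s$. It is also dense in
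$X_s$. Indeed, if $v\in X_s$ is orthogonal to $\cD_s$, then $\N v$ is constant outside $D_s$ and
harmonic inside, so $v=0$.

We fix a function $\phi_*\in C_c^\infty(\Omega\setminus\overline B_R)$ with mean $m_0$.

\begin{proposition}\label{Sweep}
For $s\in[r_0,R)$ and every $y_0=(e_0,\phi_0)\in\Y$ we have
\[
y_0\goes y^*:=\bigl(e_0,\ \phi_*+P_s(\phi_0-\phi_*)\bigr).
\]
\end{proposition}

\begin{proof}
The case $s=r_0$ is trivial. Given $\eps>0$, choose a smooth pair $\tilde y=(\tilde e,\tilde\phi)$
with $\tilde\phi-\phi_*\in\cD_s$ and $\|\tilde y-y^*\|<\eps$. For $\delta>0$, let $\bar y_j$ be given
by Proposition~\ref{Carrier}. Let $y_j$ be the solution that starts from $y_0$ and whose input is
the virtual part of the input of $\bar y_j$. Put
\[
z_j=(z_j^e,z_j^\phi):=y_j-(\bar y_j+\tilde y).
\]
For large $j$, property $b)$ gives $|\bar\phi_j|\le1$ on the support of $\tilde\phi$. Hence
$(\bar\phi_j+\tilde\phi)^3-\bar\phi_j^3$ is bounded in terms of $\tilde\phi$ alone, and
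$|\bar\phi_j|\le|\bar\phi_j+\tilde\phi|+1$. By $d)$, Lemma~\ref{Stab} applies to the solutions $y_j$
and $\bar y_j+\tilde y$ with a constant $\eta$ that depends on $\tilde y$, but not on $\delta$ or $j$.
We fix $\delta\le\min\{\eps,T/2\}$ with $\eta^2\delta\le\eps^2$. Then
\begin{gather}
\sup_{[0,2\delta]}\|z_j\|^2+\int_0^{2\delta}\bigl(\|z_j\|_\cV^2+\|z_j^\phi\|_{L^4}^4
+\|\bar\phi_jz_j^\phi\|_H^2\bigr)\quad\text{is bounded in }j,\label{zbound}\\
\|z_j(2\delta)\|\le c\bigl(\|z_j(t_1)\|+\eps\bigr)\qquad\text{for all }t_1\in[0,\delta],\label{zend}
\end{gather}
with $c$ independent of $\eps$. We look for a time $t_1$ at which $z_j$ is small.

Let $\zeta\in\cD_s$. For large $j$ we have $|\bar\phi_j|\le1$ on the support of $\zeta$, and
\eqref{eqphi} gives
\begin{equation}\label{dz}
\Bigl|\frac d{dt}(z_j^\phi,\zeta)_*+\iO(z_j^\phi)^3\zeta\Bigr|\le\kappa_j(t)\|\zeta\|_V .
\end{equation}
Here $\kappa_j$ is a fixed multiple of $1+\|z_j\|_\cV+\|z_j^\phi\|_{L^4}^2$, so it is bounded in
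$L^2(0,\delta)$. Moreover, $\dt z_j^e$ is bounded in $L^2(0,\delta;W')$. By Ascoli's theorem, along
a subsequence,
\[
\bigl(z_j^e(t),P_sz_j^\phi(t)\bigr)\rightharpoonup z(t)=(z^e(t),z^\phi(t))\quad\text{in }\Y_0
\quad\text{for every }t\in[0,\delta].
\]
The limit is weakly continuous, and $z(0)=y^*-\tilde y$ by $a)$.

By $c)$ and \eqref{zbound}, every weak limit point of $z_j^\phi$ in $L^2(0,\delta;V)$ vanishes in
$(0,\delta)\times D_s$, and therefore coincides with $z^\phi$. Thus
\[
z^\phi\in L^2(0,\delta;V\cap X_s)\cap L^4(0,\delta;L^4(\Omega)\cap X_s).
\]
Passing to the limit in \eqref{dz} and using the density of $\cD_s$, we see that $\dt z^\phi$ lies in
the dual of this space, the pivot space being $X_s$. Hence $z^\phi\in C^0([0,\delta];X_s)$
\cite[Ch.~IV, Thm.~1.17]{GGZ}. Likewise $z^e\in L^2(0,\delta;H)\cap H^1(0,\delta;W')$ is continuous
with values in $V'$.

By this continuity and Fatou's lemma, there is $t_1\in(0,\delta)$ such that $\|z(t_1)\|<\eps$ and,
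along a subsequence, $\|z_j(t_1)\|_\cV+\|\bar\phi_j(t_1)z_j^\phi(t_1)\|_H$ is bounded. A further
subsequence of $z_j(t_1)$ converges strongly in $\Y_0$. By $c)$, the second component of its limit
belongs to $X_s$, so the limit is $z(t_1)$. Now \eqref{zend} and $a)$ give
$\|y_j(2\delta)-y^*\|\le c\eps$ for some $j$. Since $y_j(2\delta)\in\cR_{4\eps}(y_0)$ by
Lemma~\ref{Virt} and $\eps$ is arbitrary, the proof is complete.
\end{proof}

\begin{proposition}\label{Enlarge}
The ball $B_R$ is accessible.
\end{proposition}

\begin{proof}
The set $U$ and the rotated copies of the sets $D_s$, $s<R$, cover $B_R$. So it suffices to show
that $D_s$ is accessible. Let $Z$ be the closed linear span in $V_0'$ of
\[
\{P_a\Delta\zeta:\ r_0\le a\le s,\ \zeta\in C_c^\infty(U)\}.
\]
Let $s\ge a_1\ge\dots\ge a_N\ge r_0$ and $\zeta_i\in C_c^\infty(U)$. Starting from any $(e,\phi)$, we
apply Proposition~\ref{Sweep} to $D_s$. Then, for $i=1,\dots,N$, we add $(0,\Delta\zeta_i)$ and apply
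Proposition~\ref{Sweep} to $D_{a_i}$. Since $X_s\subset X_{a_1}\subset\dots\subset X_{a_N}$, the
$i$-th step just adds $(0,P_{a_i}\Delta\zeta_i)$. Hence
\[
(e,\phi)\goes\bigl(e,\ \phi-(I-P_s)(\phi-\phi_*)+z\bigr)\qquad\text{for all }z\in Z .
\]
By \eqref{perp}, it remains to prove that $X_s^\perp\subset Z$, that is, $Z^\perp\subset X_s$.

Let $v\in Z^\perp$. This means that $P_av=0$ in $U$ for all $a\in[r_0,s]$. By \eqref{perp} we can
write $P_av-P_sv=\Delta w_a$ with $w_a\in H_0^1(D_s)$. The function $w_a$ is harmonic in the
connected set $U\cup D_a$ and vanishes near the origin. Therefore $w_a=0$ in $D_a$.

Set $w:=w_{r_0}$ and recall that $P_{r_0}=I$. Since $\Delta(w-w_a)=v-P_av\in X_a^\perp$, we have
$w-w_a\in H_0^1(D_a)$. So $w1_{D_a}=w-w_a$ belongs to $V$, and consequently
$\nabla(w1_{D_a})=1_{D_a}\nabla w$. Integration over $a\in(r_0,s)$ gives
\[
\nabla\bigl((s-\Lambda)w\bigr)=(s-\Lambda)\nabla w\qquad\text{in }D_s ,
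\]
that is, $w\nabla\Lambda=0$. As $\nabla\Lambda\ne0$ a.e., we find $w=0$. Thus $v=P_sv\in X_s$.
\end{proof}

\begin{theorem}\label{All}
We have $y\goes y'$ for all $y,y'\in\Y$.
\end{theorem}

\begin{proof}
Let $U$ be the component containing $\omega$ of the union of all accessible sets. By
Proposition~\ref{Enlarge}, $U$ contains every ball centred in $U$ whose closure lies in $\Omega$.
Hence $U$ is relatively closed in $\Omega$, and $U=\Omega$. By Lemma~\ref{Access}, all square
integrable inputs are virtual. If $y,y'\in(0,m_0)+\cD$, the affine path from $y$ to $y'$ on any time
interval is a solution with such an input, so $y\goes y'$. These states are dense in $\Y$, and the
relation has closed graph.
\end{proof}

\section{Exact controllability}\label{EXACT}

Let $\hat y$ be a free solution with initial datum in $H\times V$; it exists for all positive times.
The linear part of \eqref{eqe}--\eqref{eqphi} is the self-adjoint operator $\mathcal A$ in $\Y_0$
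associated with the form
\[
\mathfrak a(y,y'):=\frac\gamma\ell\iO(\theta-\theta_\Omega)\theta'+\iO\nabla\phi\cdot\nabla\phi',
\qquad y,y'\in\cV .
\]
The remaining term is a continuous polynomial map from $\cV=D(\mathcal A^{1/2})$ into the dual of
$D(\mathcal A^{1/4})$, because $V\subset L^6(\Omega)$ and $[V_0',V_0]_{1/2}\subset H$. The free
energy keeps $\hat y$ bounded in $H\times V$. By \cite[Thm.~3.3.3 and Cor.~3.4.6]{Henry}, $\hat y$ is
continuous for $t\ge0$ and analytic for $t>0$ with values in $H\times V$. Elliptic regularity in
\eqref{eqphi} then shows that $\hat\phi$ is analytic with values in $W\subset L^\infty(\Omega)$. Thus
$\beta:=3\hat\phi^2-1$ extends to a bounded holomorphic $L^\infty(\Omega)$-valued function in a
complex neighbourhood of $[T/2,T]$.

Let $\mathcal A(t)$ be associated with the form $\mathfrak a(y,y')+\iO\beta(t)\phi\phi'$. On an
interval $[t_1,t_2]\subset[T/2,T]$ of length $\delta\le1$, we consider the linearized and the
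adjoint system
\[
\dt z+\mathcal A(t)z=(u,0)\quad(\text{respectively, }=h),\qquad\quad-\dt w+\mathcal A(t)w=0 .
\]
Write $w=(w_1,v)$, and define $q$ by $\iO q\zeta=\frac\gamma\ell(w_1,\zeta)_*$ for all $\zeta\in H$.
With an auxiliary function $m$, the adjoint system reads
\begin{equation}\label{ell}
\Delta q=-\dt q-\gamma v,\qquad\Delta v=\beta v-\ell\dt q-m,\qquad\Delta m=-\dt v,
\end{equation}
with Neumann conditions for all three functions. For \eqref{CHe}, $q$ is absent. The observation is
$O:=q|_\omega$ for \eqref{PF}. For \eqref{CHe}, $O$ is $\N v|_\omega$ minus its mean over $\omega$. For
an admissible control,
\begin{equation}\label{dual}
(z(t_2),w(t_2))-(z(t_1),w(t_1))=\int_{t_1}^{t_2}\!\!\int_\omega uO
\qquad(\text{respectively, with }h\text{ in place of }u).
\end{equation}

We use the classical Carleman estimate for the Neumann Laplacian \cite{FI,LR97}. For every nonempty
open set $\omega'\subset\Omega$ there are $\psi\in C^2(\overline\Omega)$ and $c,\lambda_0>0$ such
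that, for all $\zeta\in W$ and $\lambda\ge\lambda_0$,
\begin{equation}\label{carl}
\lambda^{3/2}\|e^{\lambda\psi}\zeta\|_H+\lambda^{1/2}\|e^{\lambda\psi}\nabla\zeta\|_H
\le c\bigl(\|e^{\lambda\psi}\Delta\zeta\|_H+\lambda^{3/2}\|e^{\lambda\psi}\zeta\|_{L^2(\omega')}\bigr).
\end{equation}

\begin{lemma}\label{Interp}
There are $C_1>0$ and $\nu\in(0,1)$, independent of $t_1$ and $t_2$, such that every solution of
the adjoint system satisfies
\[
\|w(t_1)\|\le e^{C_1/\delta^2}\,\|O\|_{L^1((t_1,t_2)\times\omega)}^{\nu}\,\|w(t_2)\|^{1-\nu}.
\]
\end{lemma}

\begin{proof}
We may assume that $\|w(t_2)\|=1$ and $\eta:=\|O\|_{L^1}\le1$. Let $t_0:=(t_1+t_2)/2$. Since the
forms are holomorphic in $t$, $w$ extends holomorphically to a truncated sector of fixed opening with
vertex $t_2$ \cite[Sect.~5.7]{Tanabe}. The energy estimate along rays bounds it there in $\Y_0$. By
Cauchy's estimates and elliptic regularity in \eqref{ell}, $\mathbf w:=(q,v,m)$ is holomorphic with
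values in $W^3$, and bounded by $c\delta^{-c}$, on a disc $|t-t_0|\le\delta/c$.

Call a quantity \emph{small} if it is at most $c\delta^{-c}\eta^a$ for some fixed $a>0$.
Interpolating the $L^1$ norm of $O$ with the bounds on $O$ and $\dt O$ in $L^\infty(\omega)$, we see
that $\|O(t)\|_{L^2(\omega)}$ is small on a real interval $|t-t_0|\le\delta/c$. By the two-constants
theorem and Cauchy's estimates, $O$ and $\dt O$ are small in $L^2(\omega)$ on a smaller disc. Now in
$\omega$ we have
\[
v=-\gamma^{-1}(\dt O+\Delta O)\quad(\text{respectively, }v=-\Delta O),\qquad
m=\beta v-\ell\dt q-\Delta v .
\]
Multiply these identities by the conjugates of $v$ and $m$ times nested cutoff functions, and
integrate by parts twice. By the bound in $W^3$, $\mathbf w$ is small in $L^2(\omega')$, for a fixed
ball $\omega'\Subset\omega$, on a disc $|t-t_0|\le\varrho:=\delta/c$.

Given an integer $J\ge1$, put $K:=2J/\varrho$ and $\mathbf w_j:=K^{-j}\dt^j\mathbf w(t_0)$. For
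$j\le J$, Cauchy's estimates give
\[
\|\mathbf w_j\|_H\le c\delta^{-c}2^{-j},\qquad
\|\mathbf w_j\|_{L^2(\omega')}\le c\delta^{-c}2^{-j}\eta^a,\qquad
\binom jiK^{-i}\|\dt^i\beta(t_0)\|_\infty\le c\,2^{-i}.
\]
Differentiating \eqref{ell} $j$ times, we therefore obtain
\[
|\Delta\mathbf w_j|\le cK|\mathbf w_{j+1}|+c\sum_{i=0}^j2^{-i}|\mathbf w_{j-i}|\qquad\text{for }j<J .
\]
Apply \eqref{carl} to each $\mathbf w_j$ and sum over $j<J$. If $\lambda^{3/2}$ is a large fixed
multiple of $K$, the integrals over $\Omega$ on the right are absorbed, except that of
$\mathbf w_J$. Thus
\[
\|w(t_1)\|\le c\|w(t_0)\|\le c\|\mathbf w_0\|_V\le c\,\delta^{-c}e^{c\lambda}\bigl(2^{-J}+\eta^a\bigr).
\]
By Young's inequality, $c\lambda\le c(J/\delta)^{2/3}\le J/6+c/\delta^2$. Hence
$\|w(t_1)\|\le e^{c/\delta^2}(e^{-J/2}+e^{J/6}\eta^a)$. Choosing $J$ as the first integer greater
than $a\log(1/\eta)$, or letting $J\to\infty$ if $\eta=0$, we obtain the claim.
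\end{proof}

\begin{proposition}\label{Local}
There is $\eta_0>0$ such that, if $t\in[T/2,3T/4]$ and $\|y(t)-\hat y(t)\|\le\eta_0$, then an
admissible control on $(t,T)$ yields $y(T)=\hat y(T)$.
\end{proposition}

\begin{proof}
Suppose that $\|y(t)-\hat y(t)\|\le\eta$ with $\eta$ small, and define $\delta$ by
$e^{C_1/(\nu\delta^2)}=\eta^{-1/8}$. We first apply no control. By Lemma~\ref{Stab}, at some time
$t_1\in[t,t+\delta]$ the difference $z_1:=y(t_1)-\hat y(t_1)$ satisfies $\|z_1\|\le c\eta$ and
$\|z_1\|_\cV\le c\delta^{-1/2}\eta$. Let $t_2:=t_1+\delta$. Lemma~\ref{Interp} and Young's
inequality give
\[
|(z_1,w(t_1))|\le c\eta\bigl(\eta^{-1/4}\|O\|_{L^1}+\eta^{\nu/8}\|w(t_2)\|\bigr)
\]
for all solutions of the adjoint system. By the Hahn--Banach theorem and \eqref{dual}, there is an
admissible control, bounded by $c\eta^{3/4}$, for which the solution of the linearized system with
$z(t_1)=z_1$ satisfies $\|z(t_2)\|\le c\eta^{1+\nu/8}$. Testing that system with $\dt z$ shows that
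$\sup_{[t_1,t_2]}\|z\|_\cV\le c\eta^{3/4}$.

We use the same control in the nonlinear system. The function $\hat y+z$ solves this system up to
the additional input $(0,3\hat\phi z_\phi^2+z_\phi^3)$, where $z_\phi$ is the second component
of~$z$. This input is $O(\eta^{3/2})$ in $H$. By Lemma~\ref{Stab},
\[
\|y(t_2)-\hat y(t_2)\|\le c\eta^{1+\nu/8}+c\eta^{3/2}\le\eta^{1+\nu/16}.
\]
We iterate with $\eta_{i+1}:=\eta_i^{1+\nu/16}$. The controls are uniformly bounded, and the total
duration is at most $c\sum_i|\log\eta_i|^{-1/2}\le c|\log\eta_0|^{-1/2}$. This is less than $T/4$ if
$\eta_0$ is small. By continuity, $y=\hat y$ at the end of the process, and from then on we apply no
control.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Exact}]
Let the system evolve freely up to time $T/2$. Given $\eps>0$, Theorem~\ref{All} brings it within
distance $\eps$ of $\hat y(T/2)$ at some time $t\in[T/2,T/2+\eps]$. For small $\eps$, the continuity
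of $\hat y$ allows us to apply Proposition~\ref{Local}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Approx}]
Let $\hat y$ be the free solution that equals the given target at time $T-\delta$. By
Theorem~\ref{Exact} on $(T-\delta,T)$, the state $\hat y(T)$ is reachable at time $T$. It tends to the
target in $H\times V$ as $\delta\to0$.
\end{proof}

\section{Singular potentials}\label{SING}

We prove Theorem~\ref{Singular}. Under \eqref{hpsing}, the energy
$\iO(\frac12|\nabla\phi|^2+\cW(\phi))$, with domain $\mathcal K\cap V$, is lower semicontinuous in
$V'$. It becomes convex when a multiple of $\|\phi\|_*^2$ is added. Equation \eqref{CHe} is its
gradient flow with source $h$. By \cite[Ch.~III]{Brezis} there is a unique solution, continuous in
$V'$ with values in $\mathcal K$, and it is a Lipschitz function of $\phi_0$. The subgradient
inequality gives, for every $\psi\in\mathcal K\cap V$,
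\begin{equation}\label{evi}
\int_0^\delta\!\!\iO\N h\,(\psi-\phi)\le C_\psi\qquad\text{for }\delta\le T,
\end{equation}
where $C_\psi$ does not depend on $h$.

It suffices to approach $\phi_1$ at some time less than an arbitrary $\delta>0$, because we can do
so starting at $T-\delta$ and then let the state evolve freely. By density in the norm of $V'$, we
may assume that $\phi_1$ takes only the values $\pm1$. Fix $\kappa>0$.

We first use Runge's argument. Choose finitely many small disjoint closed cubes $C_i\subset\Omega$,
with union $C$, and signs $s_i$, such that $\sum_is_i1_{C_i}=\phi_1$ outside a set of measure
$\kappa/2$. The set $\Omega\setminus C$ is connected and meets $\omega$. Let $\xi\in L^2(C)$ be
orthogonal to all the functions
\[
g=\N h+\text{const},\qquad h\in L^\infty(\omega),\quad h_\Omega=0 .
\]
Then $\xi_\Omega=0$, and $\N\xi$ is constant in $\omega$ and harmonic in $\Omega\setminus C$. So it
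is constant in $\Omega\setminus C$, which forces $\int_{C_i}\xi=0$ for each $i$. Hence the functions
$g$ approximate $\sum_is_i1_{C_i}$ in $L^2(C)$. We pick one such that $g\phi_1\ge1/2$ outside a
subset of $\Omega$ of measure $\kappa$.

By monotonicity of the level sets of $g$, there are $a\in\R$ and $\psi_*\in\mathcal K$ such that
$\psi_*=\operatorname{sign}(g-a)$ where $g\ne a$. Then
\[
\iO g(\psi_*-v)=\iO|g-a|\,|\psi_*-v|\qquad\text{for all }v\in\mathcal K .
\]
We use the control $Nh$ in \eqref{evi}, first taking $\psi$ close to $\psi_*$ in $H$ and then $N$
large. This yields a time $t<\delta$ with $\iO|g-a|\,|\psi_*-\phi(t)|\le\kappa$.

Suppose that $a\ge0$; the other case is symmetric. On $\{\phi_1=-1\}$ we have $g-a\le-1/2$, up to a
set of measure $\kappa$. Thus $\int_{\{\phi_1=-1\}}(1+\phi(t))\le4\kappa$. Since $\phi(t)$ and
$\phi_1$ have the same mean, $\int_{\{\phi_1=1\}}(1-\phi(t))$ has the same value. Hence
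$\|\phi(t)-\phi_1\|_H^2\le16\kappa$, and $\kappa$ is arbitrary.\qed

\end{document}
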